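\documentclass[preprint,aps]{revtex4-2}
\usepackage{amsmath,amssymb}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\sech{\operatorname{sech}}
\def\im{\operatorname{Im}}
\def\re{\operatorname{Re}}
\begin{document}

\title{Validity of the Korteweg-de Vries Hierarchy for the Regularized Long-Wave Equation on the Seventh-Order Time Scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider solutions of the regularized long wave (RLW) equation of length $1/\epsilon$ and amplitude $\epsilon^2$, with an arbitrary smooth localized profile. We prove that the first three flows of the Korteweg-de Vries hierarchy, each in its own slow time, describe these solutions for all times of order $\epsilon^{-7}$. The profile may contain any number of solitons and radiation of any size. The wave-field is approximated uniformly in space, and the radiation is followed through its reflection coefficient. The obstacle to asymptotic integrability, which is formally as large as the third flow, is shown to have only one effect on this time scale: a constant shift of relative order $\epsilon^4$ in the wave number of each soliton.
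\end{abstract}
\maketitle

\section{Introduction}

The regularized long wave (RLW) equation \cite{pere,bbm},
\be
u_t+u_x-u_{xxt}-6uu_x=0, \label{rlw}
\ee
is a nonintegrable model for the waves that the Korteweg-de Vries (KdV) equation also describes. Its linear frequency, $k-k^3+k^5-k^7+\cdots$, suggests that waves of length $1/\epsilon$ evolve on the time scales $\epsilon^{-3},\epsilon^{-5},\epsilon^{-7},\dots$ Kraenkel, Manna, Merle, Montero and Pereira \cite{source} assigned one flow of the KdV hierarchy to each scale. For a single solitary wave they removed the secular terms at every order and summed the series. For general solutions they met, at the third flow, the obstacle of Kodama and Mikhailov \cite{komi}, and concluded that the scheme does not extend to two or more solitons.

For general profiles, the rigorous theory covers only the first of these scales. The KdV approximation of Eq.~(\ref{rlw}) holds for $t\lesssim\epsilon^{-3}$ \cite{bps}. The longest interval known to us, $t\lesssim\epsilon^{-3}|\log\epsilon|$, is due to Hong, Jang and Yang \cite{hjy}; see \cite{hj} for the Boussinesq equation. Kodama's normal form \cite{ko,hk} has produced the higher flows for water waves \cite{bam} and for lattices \cite{gpr}. The available error estimates, however, expire before these flows have a visible effect, and reaching longer times is an open problem \cite{gp,bcm}. The hierarchy has also been justified as a limit of another integrable hierarchy \cite{weg}. Descriptions of RLW solutions for all time concern special configurations, such as one solitary wave \cite{mw}, or two with very different or nearly equal sizes \cite{mmm}.

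In this paper we justify the multiple-time description for arbitrary localized profiles and all $t\lesssim\epsilon^{-7}$. This includes the scale on which the obstacle should act. The precise statement is given by Eqs.~(\ref{res1})--(\ref{res3}).

We first reduce the obstacle to a single quartic term and show that no derivatives are lost on the long time interval. We then treat the solitons and the radiation separately. The central estimate bounds the amplitude of the radiation by the accumulated effect of the obstacle. Since the obstacle is in turn bounded by that amplitude, we obtain an integral inequality whose only solution is zero. Following a reflection coefficient under a perturbed flow is an old idea \cite{kn}, which Deift and Zhou \cite{dz} made rigorous for the defocusing Schr\"odinger equation. Their proof rests on decay rates, and ours needs none for the radiation.

\section{Multiple-Time Formalism}

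We put $\delta=\epsilon^2$, $u=\epsilon^2v$, and use the slow variables of \cite{source}:
\be
\xi=\epsilon(x-t),\qquad \tau\equiv\tau_3=\epsilon^3t,\qquad \tau_5=-\epsilon^5t,\qquad \tau_7=\epsilon^7t. \label{slow}
\ee
With $v_n=\partial_\xi^nv$, the problem becomes
\be
v_\tau-\delta v_{\xi\xi\tau}=F_3(v)\equiv-v_3+6vv_1,\qquad v(\xi,0)=q_0(\xi). \label{v}
\ee
We assume only that \emph{$q_0$ is a real Schwartz function, independent of $\epsilon$, with $e^{a_0\xi}q_0\in L^2$ for some $a_0>0$}. The solution is global \cite{bbm} and remains in the Schwartz class. We fix an arbitrary $\bar\tau>0$ and study the interval $0\le\tau\le\bar\tau\delta^{-2}$, that is, $0\le\tau_7\le\bar\tau$. Constants may depend on $q_0$ and $\bar\tau$, but not on $\delta$ or on time. The letter $\gamma$ stands for various positive constants, and $\|\cdot\|_p$ is the $L^p$ norm.

Let $F_{2n+1}$ be the flow of the KdV hierarchy with linear part $(-1)^nv_{2n+1}$. For instance, $F_5=v_5-10vv_3-20v_1v_2+30v^2v_1$. In the single time $\tau$, the first four flows combine into
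\be
{\cal K}=F_3-\delta F_5+\delta^2F_7-\delta^3F_9.
\ee
We denote by $H_m$ the KdV integral with quadratic part $\int v_m^2$. Bounds on $H_0,\dots,H_m$ control the Sobolev norm of order $m$.

The solitary waves of Eq.~(\ref{v}) have profile $S_\kappa$ and speed $c(\kappa)$, where
\be
S_\kappa=\frac{Q_\kappa}{1-4\delta\kappa^2},\qquad c(\kappa)=\frac{4\kappa^2}{1-4\delta\kappa^2},\qquad Q_\kappa(\xi)=-2\kappa^2\sech^2\kappa\xi .
\ee
Let $q$ be the KdV solution with $q(\cdot,0)=q_0$, and let $-\kappa_1^2<\dots<-\kappa_N^2$ be the eigenvalues of $-\partial^2+q_0$. Write $p_j=4\kappa_j^2$ and $Q_j=Q_{\kappa_j}$. It is known \cite{gt} that, for certain constants $\xi_j$,
\be
q(\xi,\tau)-\sum_jQ_j(\xi-p_j\tau-\xi_j)\to0\qquad(\tau\to\infty), \label{kdvas}
\ee
uniformly for $\xi\ge p_N\tau/2$. We call $\xi\le p_N\tau/2$ the \emph{radiation region}. If $N=0$, this region is the whole line, and all steps concerning solitons are to be omitted.

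\section{Perturbation Theory}

Kodama's transformation contains integrals of $v$, which need not stay bounded. We therefore absorb them into the coordinates, as was done at first order in \cite{ms}. Set
\[
\Theta=-\int_\xi^\infty v,\qquad \Pi=-\int_\xi^\infty(v^2+\delta v_1^2).
\]
By Eq.~(\ref{v}), their time derivatives are local:
\be
\Theta_\tau=3v^2-v_2+\delta v_{\xi\tau},\qquad \Pi_\tau=4v^3-2vv_2+v_1^2+2\delta vv_{\xi\tau}. \label{flux}
\ee
We define a new field $w(y,s)$ by
\be
\begin{gathered}
y=\xi-\tfrac43\delta\Theta-c_5\delta^2\Pi,\qquad s=\tau-c_6\delta^2\Theta,\\
w=v+\delta\left(\tfrac{13}3v^2-\tfrac73v_2\right)+\delta^2\left(c_1v^3+c_2v_1^2+c_3vv_2+c_4v_4\right).
\end{gathered}\label{tr}
\ee

The Jacobian matrix is local and equals $I+O(\delta)$. Hence $f_0\equiv w_s-{\cal K}(w)$ is a smooth function of $\delta$ and of finitely many space-time derivatives of $v$. Expanding in $\delta$ and eliminating time derivatives with Eq.~(\ref{v}), we get
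\be
f_0=\delta G_1+\delta^2G_2+\delta^3G_3+\delta^4G_4. \label{f0}
\ee
For $n\le3$, $G_n$ is a differential polynomial of weight $2n+5$, where $v$ has weight 2 and $\partial$ has weight 1. The remainder $G_4$ is smooth and vanishes when $v$ and its derivatives do. The linear part of (\ref{tr}) is a Fourier multiplier, so it preserves the dispersion relation. Therefore $G_1,G_2,G_3$ contain no linear terms.

Let $LP=P_\tau+P_{\xi\xi\xi}-6(vP)_\xi$, evaluated at $\delta=0$. Then
\[
Lv^2=6v_1v_2-6v^2v_1,\qquad Lv_2=12v_1v_2,\qquad L(v_1\Theta)=3vv_3+3v_1v_2-3v^2v_1,
\]
and consequently
\be
G_1=\partial^2F_3+F_5+L\left(\tfrac{13}3v^2-\tfrac73v_2+\tfrac43v_1\Theta\right)=0. \label{g1}
\ee

The constants $c_1,\dots,c_6$ enter $G_2$ as the respective coefficients of
\begin{align*}
Lv^3&=18vv_1v_2+6v_1^3-6v^3v_1,\\
Lv_1^2&=3(v_2^2)_\xi+6v_1^3,\\
L(vv_2)&=3(v_1v_3)_\xi+12vv_1v_2,\\
Lv_4&=24(v_1v_3)_\xi+18(v_2^2)_\xi,\\
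L(v_1\Pi)&=3v^2v_3+6vv_1v_2+3v_1^3-2v^3v_1,\\
L(F_3\Theta)&=-3(vv_4)_\xi+\text{terms of degree at least three}.
\end{align*}
The second, third and sixth lines remove the quadratic monomials $vv_5$, $v_1v_4$, $v_2v_3$. The first and fifth lines, together with $L(v_4-8vv_2-6v_1^2)=-96vv_1v_2-36v_1^3$, then remove the cubic monomials $v^2v_3$, $vv_1v_2$, $v_1^3$. This determines the six constants and leaves
\be
G_2=\nu\,(v^4)_\xi . \label{obst}
\ee
This is the obstacle. We shall not need the value of the number $\nu$.

We shall need the image of a solitary wave under (\ref{tr}). For $Q=Q_\kappa$ and $p=4\kappa^2$,
\[
(\partial^2-p-6Q)Q^n=(n^2-1)pQ^n+(2n^2+n-6)Q^{n+1}.
\]
It follows that
\be
(\partial^2-p-6Q)P_\kappa=\nu Q^4,\qquad P_\kappa=\tfrac{\nu}{15}\left(Q^3-2pQ^2-2p^2Q\right). \label{P}
\ee
The image of $S_\kappa$ is a travelling wave with the same speed $c(\kappa)$, and it is even about its center. The profile $Q$, moving at that speed, solves $w_s={\cal K}(w)$ up to $O(\delta^4)$. The operator in (\ref{P}) has no even decaying null vector. Comparing orders in Eq.~(\ref{f0}), we find that the image has the profile
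\be
Q_\kappa+\delta^2P_\kappa+O(\delta^3). \label{image}
\ee

\section{Bounds on the Higher Derivatives}

The remainder in Eq.~(\ref{f0}) involves high derivatives of $v$, so these must be bounded by a separate argument. Suppose that, for some $\tau_*\le\bar\tau\delta^{-2}$,
\be
\|v(\tau)\|_{H^4}\le A\qquad(0\le\tau\le\tau_*). \label{H1}
\ee
We show that \emph{every Sobolev norm of $v$ is then bounded on $[0,\tau_*]$, uniformly for small $\delta$}. The method is that of multilinear energy corrections \cite{ckstt}.

For a symmetric symbol $M$, let $I_n(M)$ be the integral of $M\prod\hat v(k_i)$ over $k_1+\dots+k_n=0$, normalized by $I_n(1)=\int v^n$. Put $\beta(k)=k/(1+\delta k^2)$, $\omega(k)=k^2\beta(k)$ and $\Omega_n=\sum\omega(k_i)$. Then
\[
\frac{d}{d\tau}I_n(M)=iI_n(\Omega_nM)+iI_{n+1}({\cal N}M),
\]
where ${\cal N}M$ is the symmetrization of $3n\,\beta(k_n+k_{n+1})M(k_1,\dots,k_{n-1},k_n+k_{n+1})$.

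Fix $m\ge4$ and let $Y_m=\|v\|_{H^m}^2+\delta\|v\|_{H^{m+1}}^2$. Let $k_{\max}$ be the largest of the $|k_i|$, and let $k_*$ be one plus the third largest. We call a symbol \emph{admissible} if
\[
|M|\lesssim(1+k_{\max})^{2m}(1+\delta k_{\max}^2)\,k_*^3 .
\]
The two largest frequencies are comparable, so Young's inequality and (\ref{H1}) give $|I_n(M)|\lesssim Y_m$ for such symbols.

Expand $H_m(w)$ to first order in $\delta$, with the $c_i$ set to zero. By Eq.~(\ref{g1}), the result is a local polynomial functional of $v$ whose time derivative is formally $O(\delta^2)$. After adding a multiple of $\delta H_{m+1}$, we may write it as a finite sum $\sum I_n(M_n)$ with $M_2=k^{2m}(1+\delta k^2)$. Each $M_n$ is a polynomial, affine in $\delta$. It is homogeneous of degree $2m+4-2n$ if $\delta$ is given degree $-2$.

On $k_1+k_2+k_3=0$, with $\sigma_{ij}=k_i^2+k_ik_j+k_j^2$, we have
\[
{\cal N}M_2=-2\sum k_i^{2m+1},\qquad \Omega_3=\frac{k_1k_2k_3\,(3+\delta\sigma_{12})}{\prod(1+\delta k_i^2)} .
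\]
We replace $M_3$ by the exact solution of $\Omega_3M_3+{\cal N}M_2=0$, which agrees with it to first order in $\delta$:
\[
M_3=\frac{2\sum k_i^{2m+1}}{k_1k_2k_3}\;\frac{\prod(1+\delta k_i^2)}{3+\delta\sigma_{12}} .
\]
The first fraction is a polynomial. Now
\[
\frac d{d\tau}\sum I_n(M_n)=i\delta^2\sum_{n\ge4}I_n(\Gamma_n),\qquad \delta^2\Gamma_n=\Omega_nM_n+{\cal N}M_{n-1}.
\]
The last expression vanishes to second order at $\delta=0$. By Taylor's formula, $\Gamma_n$ is a weighted average over $0\le\delta'\le\delta$ of a finite sum of terms
\be
P(k)\,[1+\delta'b(k)]^{-3}. \label{term}
\ee
Here $P$ is a homogeneous polynomial of odd degree $2m+11-2n$, and there are three cases:
\begin{itemize}
\item $b=k_i^2$, and $k_i^5$ divides $P$;
\item $b=(k_i+k_j)^2$, and $(k_i+k_j)^3$ divides $P$;
\item $b=\sigma_{ij}/3$, and $P$ depends on $k_i,k_j$ alone. This case comes from ${\cal N}M_3$.
\end{itemize}
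Thus $\Gamma_n$ is admissible for $n\ge6$. So are $\Gamma_4$ and $\Gamma_5$ wherever $k_*\gtrsim k_{\max}$.

In the remaining region we may take $k_{1,2}=\pm K-l/2$, with $l=k_3+\dots+k_n$ and $|K|\gg k_*$. If $b$ depends only on $k_3,\dots,k_n$, the list shows that (\ref{term}) is admissible. Otherwise $b\gtrsim K^2$, and each derivative of (\ref{term}) gains a factor $1/|K|$, uniformly in $\delta'$. The sum of these latter terms is odd, and symmetric in $k_1,k_2$. It is therefore even in $K$ and odd in $(k_3,\dots,k_n)$, and it is also symmetric in those variables. Expanding in them, we find that $\Gamma_5$ is admissible and that
\[
\Gamma_4=g(K)\,l+\text{admissible},\qquad |g^{(j)}(K)|\lesssim|K|^{2m+2-j},
\]
with $g$ even.

In the same region, $\Omega_4=-\omega'(K)l+O(k_*^3)$ and $\omega'(K)\ge K^2/(1+\delta K^2)$. Let $M^\sharp$ be $g(K)/\omega'(K)$, multiplied by a smooth even cutoff to this region and summed over the choices of the two large frequencies. Then $M^\sharp$ and $\Gamma_4+\Omega_4M^\sharp$ are admissible.

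So is ${\cal N}M^\sharp$. This is immediate where $k_*\gtrsim k_{\max}$, and for the terms in which the two merged frequencies have a small sum. The other terms merge a large and a small frequency. Together they form an odd symbol of order $2m+1$, and the parity argument used for $\Gamma_5$ applies.

Consequently $E=\sum I_n(M_n)+\delta^2I_4(M^\sharp)$ satisfies
\[
|dE/d\tau|\lesssim\delta^2Y_m,\qquad |E-I_2(M_2)|\lesssim Y_{m-1}+\delta^2Y_m .
\]
Interpolation gives $Y_m\lesssim1+|E|$, and Gronwall's inequality proves the claim.

We record three consequences. First, since $v_\tau=(1-\delta\partial^2)^{-1}F_3(v)$, all space-time derivatives of $v$ are bounded in $L^2$. In particular, the bounds extend to an interval that is longer by a fixed amount at both ends. The energy estimate for $v-q$ also shows that
\be
\|v-q\|_{H^m}=O(\delta)\quad\text{on bounded time intervals}. \label{finite}
\ee

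Second, by Eq.~(\ref{flux}) and $\int\xi v_1^2=-\int\xi vv_2$,
\[
\frac d{d\tau}\int\xi^2(v^2+\delta v_1^2)=-2\int\xi\,\Pi_\tau=O(\|\xi v\|_2).
\]
Hence $\|\xi v\|_2\lesssim1+|\tau|$. Interpolation gives $|\Theta|\le\|v\|_1\lesssim(1+|\tau|)^{1/2}$, and
\[
\|v_n\|_1\lesssim\|(1+|\xi|)^{3/4}v_n\|_2\lesssim(1+|\tau|)^{3/4}\lesssim\delta^{-3/2}.
\]
Time derivatives obey the same $L^1$ bound, because $(1-\delta\partial^2)^{-1}$ is a contraction on $L^1$.

Third, for $0\le s\le\tau_*$ the level line of $s$ is a graph over $\xi$, on which $\tau=s+O(\delta)$ and $dy/d\xi=1+O(\delta)$. Integrals along it are bounded by integrals of the function and its time derivative over a strip of fixed width. So $w(\cdot,s)$ is a well defined Schwartz function, and
\be
\partial_y^nw(y,s)=v_n(\xi,s)+O(\delta)\quad\text{in }L^2\cap L^\infty. \label{wv}
\ee
Likewise $\|w(\cdot,0)-q_0\|_1\lesssim\delta$. Since $G_3$ is at least quadratic, Eq.~(\ref{f0}) gives
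\be
\|f_0-\delta^2\nu(w^4)_y\|_1\lesssim\delta^{5/2},\qquad \|f_0-\delta^2\nu(w^4)_y\|_\infty\lesssim\delta^3. \label{rem}
\ee

\section{The Solitary Waves}

Besides (\ref{H1}), suppose that for each $\tau\in[\tau_0,\tau_*]$ there are points $\tilde X_j$ with
\be
|\tilde X_j-p_j\tau|\le\eta\tau,\qquad \Big\|v-\sum_jQ_j(\cdot-\tilde X_j)\Big\|_\infty\le\eta. \label{H2}
\ee
Here $\eta$ is small and $\tau_0$ is large. We show that the parameters of the solitary waves then converge exponentially, uniformly in $\delta$. Following Pego and Weinstein \cite{pw}, we use the norm $|r|_a=\|e^{a\xi}r\|_2$.

By the implicit function theorem we can write $v=\sum S_j+r$, with $S_j=S_{k_j}(\cdot-X_j)$ and $r$ orthogonal to $Q_j(\cdot-X_j)$ and $Q_j'(\cdot-X_j)$. The matrix of these conditions is nearly diagonal, and it is invertible because $\int Q\,\partial_\kappa Q\ne0$. Fix $0<a\le a_0$ so small that $12a^2\le p_N$ and $|S_iS_j|_a\lesssim1$ for $i\ne j$. Differentiating the orthogonality conditions gives
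\be
|\dot k_j|+|\dot X_j-c(k_j)|\lesssim\min\left(\eta+\delta,\;e^{-aX_j}|r|_a\right)+e^{-\gamma\tau}. \label{mod}
\ee

Write Eq.~(\ref{v}) as $v_\tau={\cal A}v+3{\cal B}(v^2)$, with ${\cal B}=\partial(1-\delta\partial^2)^{-1}$ and ${\cal A}=-\partial^2{\cal B}$. In the weighted space $\partial$ has symbol $\zeta=ik-a$, and
\[
\re\frac{-\zeta^3}{1-\delta\zeta^2}=\frac{a^3-3ak^2-a\delta|\zeta|^4}{|1-\delta\zeta^2|^2}\le C-\frac{\gamma k^2}{1+\delta k^2}.
\]
On bounded time intervals, therefore, $e^{\tau{\cal A}}$ and $\tau^{1/2}e^{\tau{\cal A}}{\cal B}$ are bounded uniformly in $\delta$. For each $\tau>0$ they converge in operator norm as $\delta\to0$.

By Duhamel's formula, the propagator of $z_\tau={\cal A}z+{\cal B}(Wz)$ over a fixed time is then uniformly bounded for bounded $W$. In operator norm it depends continuously on $W\in L^\infty$, and it converges as $\delta\to0$, uniformly in such $W$. Taking $W=3v$ shows that $|r(\tau_0)|_a$ is bounded.

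Fix a time step $h$. We denote by $e_h$ any quantity which, for fixed $h$, tends to zero with $\delta+\eta+1/\tau_0$. On $[\tau,\tau+h]$, let $V$ be the sum of the freely moving solitary waves that coincide with the $S_j$ at time $\tau$. By (\ref{mod}), $z=v-V$ satisfies $\|z\|_\infty\le e_h$. It solves the linear equation above with $W=6V+3z$, plus a source ${\cal B}(\cdots)$ made of products of distinct solitary waves. Hence, in the weighted norm,
\[
z(\tau+h)=U_0\,r(\tau)+O\big(e_h|r(\tau)|_a+C_h\big).
\]
Here $U_0$ is the KdV propagator linearized at the sum of the $Q_j$, moving with speeds $p_j$.

Cut $r(\tau)=\sum r_j$ at the midpoints between the $X_j$, and let $U_j$ be the propagator linearized at the $j$th soliton alone. It is bounded for the weights $a/2$ and $2a$ as well. So the product of $U_jr_j$ with any other soliton has norm at most $e_h|r_j|_a$. Duhamel's formula gives $|U_0r_j-U_jr_j|_a\le e_h|r_j|_a$.

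We now use the linear stability theorem of \cite{pw}. In the frame of a KdV soliton of speed $p>a^2$, the generalized kernel of the linearized operator is spanned by $Q'$ and $\partial_\kappa Q$. On its spectral complement, the flow decays in the norm $|\cdot|_a$ at any rate smaller than $a(p-a^2)$. (This range of rates follows from the resolvent bound in Sec.~2 of \cite{mt} and the Gearhart-Pr\"uss theorem.) In our frame, $U_jr_j$ is thus a combination of those two functions plus a term of norm at most $Ce^{2a^3h}|r_j|_a$, with $C$ independent of $h$.

To pass from $z(\tau+h)$ to $r(\tau+h)$ we readjust the parameters. By (\ref{mod}) and the orthogonality conditions, the $j$th pair changes by at most $\min(e_h,Ce^{-aX_j}|z|_a)$. This adds another combination of the same functions and an error of norm $e_h|z|_a$. Finally, the orthogonality conditions bound the total combination by a constant times the remaining terms. Therefore
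\[
|r(\tau+h)|_a\le\big(Ce^{2a^3h}+e_h\big)|r(\tau)|_a+C_h .
\]
Choose $h$ large, and then $\eta$, $1/\tau_0$ and $\delta$ small, so that the bracket is at most $e^{3a^3h}$. Iteration gives $|r|_a\lesssim e^{ap_N\tau/4}$.

It follows by interpolation that $r$ and its derivatives are $O(e^{-\gamma\tau})$ in $L^2\cap L^\infty$ outside the radiation region. The right side of (\ref{mod}) is also $O(e^{-\gamma\tau})$. With $k_j^*=k_j(\tau_*)$, both $k_j$ and $X_j-c(k_j^*)\tau$ therefore vary by $O(e^{-\gamma\tau'})$ after any time $\tau'$. At a fixed large $\tau'$, Eqs.~(\ref{finite}) and (\ref{kdvas}) identify their values. If $\tau_*\to\infty$ as $\delta\to0$, we conclude that
\be
\begin{gathered}
k_j^*\to\kappa_j,\qquad k_j(\tau)=k_j^*+O(e^{-\gamma\tau}),\\
X_j(\tau)=c(k_j^*)\tau+\xi_j+O(e^{-\gamma\tau})+o(1).
\end{gathered}\label{sol}
\ee

\section{The Radiation}

We recall some facts about $-\partial^2+w$ for a real Schwartz potential \cite{dt,zf}. At energy $k^2$, the scattering solutions behave as
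\[
\psi_\pm\sim Te^{\pm iky},\qquad \psi_\mp\sim e^{\mp iky}+R_\pm e^{\pm iky}\qquad(y\to\pm\infty).
\]
For $k>0$ they satisfy
\be
\bar\psi_\pm=\bar T\psi_\mp+\bar R_\mp\psi_\pm,\qquad |T|^2+|R_\pm|^2=1. \label{unit}
\ee
The functions $\psi_\pm$ and $T$ are analytic in the first quadrant and continuous up to $k>0$. A variation $f$ of the potential produces
\be
\dot R_\pm=\frac1{2ik}\int f\psi_\mp^2,\qquad \dot T=\frac1{2ik}\int f\psi_+\psi_- . \label{var}
\ee
Along $F_{2n+1}$ one has $\dot R_\pm=\pm i(2k)^{2n+1}R_\pm$, while $T$ and the eigenvalues are constant. Let $\lambda_1<\lambda_2<\cdots$ be the negative eigenvalues, with the list completed by zeros, and let $\ell=-\log|T|^2$. Then
\be
H_0=\frac{16}3\sum|\lambda_j|^{3/2}+\frac8\pi\int_0^\infty k^2\ell\,dk,\qquad
H_1=-\frac{64}5\sum|\lambda_j|^{5/2}+\frac{32}\pi\int_0^\infty k^4\ell\,dk. \label{trace}
\ee
A superscript $0$ marks the data of $q_0$. The functions $R_\pm^0$ decay rapidly, and $|T^0|\gtrsim\min(k,1)$.

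In this section we take a sequence $\delta_n\to0$ and smooth paths of real Schwartz potentials, defined for $0\le s\le s_n$ and uniformly bounded in each Sobolev space. We suppose that
\be
w_s={\cal K}(w)+f,\qquad \|w(0)-q_0\|_1\to0,\qquad \int_0^{s_n}\|f\|_1\,ds\le{\cal F}+o(1). \label{path}
\ee
The final potential is called $w_n$.

\subsection{Evolution of the scattering data}

Put
\[
\varphi=s\left[(2k)^3-\delta(2k)^5+\delta^2(2k)^7-\delta^3(2k)^9\right],\qquad \Delta_\pm=R_\pm e^{\mp i\varphi}-R_\pm^0 .
\]
The diagonal Green function at a large negative energy is uniformly bounded. Its eigenfunction expansion gives
\[
\sup_y\int_0^\infty\frac{|\psi_+|^2+|\psi_-|^2}{1+k^2}\,dk\lesssim1 .
\]
We integrate Eq.~(\ref{var}) along the segment from $q_0$ to $w(0)$ and then along the path. The result is
\be
\int_0^\infty\frac{k}{1+k^2}\left(|\Delta_+|+|\Delta_-|+|T-T^0|\right)dk\lesssim{\cal F}+o(1). \label{L1}
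\ee
The normalized eigenfunctions and the gradients of the $H_m$ are uniformly bounded. Hence $\int w$, each $\lambda_j$ and each $H_m$ also change by $O({\cal F})+o(1)$.

Newly created eigenvalues satisfy $\sum_{j>N}|\lambda_j|^{5/2}\lesssim|\lambda_{N+1}|H_0$. Equation (\ref{trace}) therefore yields $\int k^4(\ell-\ell^0)\lesssim{\cal F}+o(1)$. Since $-\log(1-|z|^2)-|z|^2$ is convex on the unit disc,
\[
\ell-\ell^0-\frac{2\re(\overline{R^0_\pm}\Delta_\pm)}{|T^0|^2}\ge|\Delta_\pm|^2 .
\]
Moreover $k^4|R_\pm^0|/|T^0|^2\lesssim k/(1+k^2)$, so (\ref{L1}) controls the term linear in $\Delta_\pm$. We obtain
\be
\int_0^\infty k^4\left(|\Delta_+|^2+|\Delta_-|^2+|\ell-\ell^0|\right)dk\lesssim{\cal F}+o(1). \label{L2}
\ee

\subsection{Amplitude of the radiation}

Suppose now that $s_n\to\infty$. Suppose also that, for each $j\le N$, a translate of $w_n$ converges locally to $Q_j$, and that the $N$ centers move apart. Let $y_n$ be any points whose distance from all these centers tends to infinity. We shall prove that
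\be
\limsup_{n\to\infty}|w_n(y_n)|^2\lesssim{\cal F}\log(2+1/{\cal F}), \label{key}
\ee
the right side being zero if ${\cal F}=0$. We may assume that ${\cal F}$ is small, and we pass to subsequences freely.

Translate $y_n$ to the origin, keeping the notation $\Delta_\pm$ for the untranslated potential. Then $w_n$ converges locally uniformly to a bounded smooth function $w_\infty$. We show that $w_\infty$ is nearly reflectionless. Reflectionless limits of translates are familiar from Remling's work \cite{rem}. Here the cause is different: it is the rapid oscillation of $e^{i\varphi}$.

\emph{Bounds at complex wave number.} Let $m_\pm=\psi_\pm'/\psi_\pm$ be the Weyl functions, and let $k$ stay in a compact subset of $\re k>0$, with $\im k>0$. As $\pm m_\pm$ are Herglotz functions of $k^2$ and the potentials are bounded, $|m_\pm|\lesssim1/\im k$. The function $g=m_+-ik$ vanishes at $y=\pm\infty$ and solves $g'=w_n-2ikg-g^2$. Hence
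\[
\left(\frac{|g|^2}{\im m_+}\right)'=\frac{2w_n\re g+2|g|^2\im k}{\im m_+}+\frac{|g|^2\im(k^2)}{(\im m_+)^2}.
\]
Integration gives $\|g/\im m_+\|_2\le2\|w_n\|_2/\im(k^2)$, so that $\int|g|^2\lesssim(\im k)^{-4}$.

Now $\log\psi_+(0)=\int_{-\infty}^0g$ and $\log T=\int g$. We evaluate these integrals from the equation for $g$, and treat $\psi_-$ in the same way. Define
\[
\mu_n=\int_{-\infty}^0w_n,\qquad \chi_{\pm,n}=e^{\pm i\mu_n/(2k)}\begin{pmatrix}\psi_\pm(0)\\ \psi_\pm'(0)\end{pmatrix}.
\]
Since $\int w_n$ is bounded, the logarithms of $T_n$ and of the first components of $\chi_{\pm,n}$ are $O((\im k)^{-4})$. No bound on $\mu_n$ is needed.

\emph{Passage to the limit.} Consider the Weyl matrix at the origin,
\[
{\cal M}=\frac1{m_--m_+}\begin{pmatrix}1&\frac12(m_++m_-)\\ \frac12(m_++m_-)&m_+m_-\end{pmatrix},\qquad \det{\cal M}=-\frac14 .
\]
For $k>0$, Stone's formula reads $\rho_n\equiv\sum_\pm\chi_{\pm,n}\chi_{\pm,n}^*=4k\im{\cal M}_n$. The Weyl functions converge to those of $w_\infty$. So the measures $\rho_n\,dk$ converge locally to a measure whose absolutely continuous part has density $\rho=4k\im{\cal M}_\infty$. Because $\im{\cal M}_\infty\ge0$, we have $\det\im{\cal M}_\infty\le|\det{\cal M}_\infty|$, and thus
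\be
\det\rho\le4k^2. \label{det}
\ee
In particular, $\chi_{\pm,n}$ and $T_n$ have weak limits $\chi_\pm$ and $T^\infty$ in $L^2_{\rm loc}(0,\infty)$.

Over an interval $J=[k_1,k_2]\subset(0,\infty)$, erect the isosceles triangle with base angles $\pi/20$, and put
\[
{\cal E}(k)=\exp\left[-(k-k_1)^{-5}-(k_2-k)^{-5}\right].
\]
The functions ${\cal E}\chi_{\pm,n}$ and ${\cal E}T_n$ are uniformly bounded on the slanted sides, and bounded in $L^2$ on the base. They are therefore bounded in the Hardy (Smirnov) space of the triangle. It follows that the weak limits are the boundary values of the interior limits. Almost everywhere, then, $\chi_\pm$ is a nonzero multiple of $(1,m_\pm^\infty)^T$, and
\be
\det(\chi_+,\chi_-)=-2ikT^\infty. \label{wr}
\ee

\emph{The defect.} Let $D(k)$ be the weak limit of the bounded functions
\[
|\Delta_+|^2+|\Delta_-|^2+(|T_n|-|T^0|)^2+|T_n-T^\infty|^2 .
\]
We claim that
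\be
\int_0^1kD\,dk+\int_1^\infty k^4D\,dk\lesssim{\cal F}. \label{D}
\ee
On $(0,1)$ this follows from (\ref{L1}), because the weak limit $T^\infty$ minimizes the limiting mean square distance to $T_n$. On $(1,\infty)$, Eq.~(\ref{L2}) handles the first three terms.

For the fourth, let $d$ be the absolutely continuous density of the limit of $|\ell_n-\ell^0|\,dk$. The weak limit of $|T_n|^2=e^{-\ell_n}$ is at most $|T^0|^2+d$. The analytic functions $\log T_n$ converge with a uniform polynomial bound in $1/\im k$, so their boundary values converge as distributions. By Fatou's theorem, $-\log|T^\infty|^2$ is the absolutely continuous density of the limit of $\ell_n\,dk$. It is thus at most $\ell^0+d$, whence $|T^\infty|^2\ge|T^0|^2-d$. So the weak limit of $|T_n-T^\infty|^2$ is at most $2d$, and (\ref{L2}) completes the proof of (\ref{D}).

\emph{Effect of the oscillation.} Equation (\ref{unit}) becomes
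\be
\bar\chi_{\pm,n}=\bar T_n\chi_{\mp,n}+\overline{(R^0_\mp+\Delta_\mp)}\,e^{\pm i\Phi_n}\chi_{\pm,n},\qquad \Phi_n=\varphi+2ky_n-\frac{\mu_n}k. \label{osc}
\ee
After division by $s_n+|y_n|+|\mu_n|\to\infty$, the phase $\Phi_n$ converges to a nonzero linear combination $\Phi$ of $k^3$, $k$ and $1/k$. Its derivative has finitely many zeros.

Take a short interval $J$ on which $\Phi'>0$. On the slanted sides of its triangle, $e^{i\Phi_n}$ tends to zero boundedly. By Cauchy's theorem, $\int_J{\cal E}Pe^{i\Phi_n}\chi_{+,n}\,dk\to0$ for every polynomial $P$. The functions ${\cal E}P$ are dense in $L^2(J)$, so $e^{i\Phi_n}\chi_{+,n}$ tends weakly to zero. By Eq.~(\ref{osc}), the vector $\Psi=\bar\chi_+-\overline{T^\infty}\chi_-$ is then the weak limit of
\[
\overline{(T_n-T^\infty)}\,\chi_{-,n}+\bar\Delta_-e^{i\Phi_n}\chi_{+,n}.
\]

Apply the Cauchy-Schwarz inequality on intervals shrinking to a point. Almost everywhere, it gives the matrix inequalities $\Psi\Psi^*\le D\rho$ and $\chi_-\chi_-^*\le\rho$. With (\ref{det}), these imply
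\[
|\det(\bar\chi_+,\chi_-)|^2=|\det(\Psi,\chi_-)|^2\le D\det(2\rho)\le16k^2D .
\]
Where $\Phi'<0$, the lower sign in Eq.~(\ref{osc}) leads to the same bound. Dividing by (\ref{wr}), we have for almost every $k>0$
\be
\left|\frac{m_-^\infty-\overline{m_+^\infty}}{m_-^\infty-m_+^\infty}\right|\le\frac{2\sqrt D}{|T^\infty|}. \label{refl}
\ee

\emph{The trace formula.} Let $\pi\alpha(\lambda)\in[0,\pi]$ be the argument of the diagonal Green function $1/(m_-^\infty-m_+^\infty)$ at energy $\lambda+i0$. If the spectrum lies in $[E_0,\infty)$, the formula of Gesztesy and Simon \cite{gs}, valid for continuous potentials bounded below, states that
\be
w_\infty(0)=E_0+\lim_{b\downarrow0}\int_{E_0}^\infty e^{-b\lambda}\,[1-2\alpha(\lambda)]\,d\lambda. \label{xi}
\ee
We may take $E_0=-C{\cal F}$. Indeed, a compactly supported trial function for $w_\infty$, together with one for each soliton, gives $N+1$ trial functions with disjoint supports for $w_n$. The assertion follows from the min-max principle and $\lambda_{N+1}\ge-C{\cal F}-o(1)$.

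For $\lambda=k^2$, we have $|1-2\alpha|\le|\cos\pi\alpha|$, and the latter is at most the left side of (\ref{refl}). The definition of $D$ also gives $\big||T^\infty|-|T^0|\big|\le2\sqrt D$. Distinguishing whether or not $|T^\infty|\ge|T^0|/2$, we find
\[
|1-2\alpha|\le\min\left(1,\,4\sqrt D/|T^0|\right).
\]
For any $0<k_0<1$, Eqs.~(\ref{xi}) and (\ref{D}) now yield
\[
|w_\infty(0)|\lesssim{\cal F}+k_0^2+\int_{k_0}^1\sqrt D\,dk+\int_1^\infty k\sqrt D\,dk
\lesssim k_0^2+\sqrt{{\cal F}\,(1+|\log k_0|)}.
\]
We choose $k_0={\cal F}^{1/4}$, or let $k_0\to0$ if ${\cal F}=0$. This proves (\ref{key}).

The argument allows $\delta_n=0$ and $f=0$. Applied to $q$, it shows that (\ref{kdvas}) holds uniformly on the whole line.

\section{Elimination of the Obstacle}

Choose $A$ so that $\|v\|_{H^4}\le A-1$ whenever $|H_m(v)-H_m(q_0)|\le1$ for all $m\le4$. Choose $\eta$ and $\tau_0$ so that Sec.~V applies with $2\eta$, and so that $q$ satisfies (\ref{H2}) with $\eta/2$ for $\tau\ge\tau_0$. Let $\tau_*\le\bar\tau\delta^{-2}$ be the largest time up to which (\ref{H1}) and (\ref{H2}) hold. By (\ref{finite}), $\tau_*\to\infty$. Both hypotheses persist, with doubled constants, for a fixed time beyond $\tau_*$.

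The term (\ref{obst}) is not small on the solitons, so we subtract their response to it. Let $y=y_j(s)$ be the image of the curve $\xi=X_j(\tau)$. Then $\dot y_j=p_j+O(e^{-\gamma s})+o(1)$. Set
\[
\tilde w=w-\delta^2\sum_jP_{\kappa_j}(y-y_j(s)),
\]
with the sum switched on smoothly during $\tau_0+1\le s\le\tau_0+2$. The function $f=\tilde w_s-{\cal K}(\tilde w)$ obeys $\|f\|_1\lesssim\delta^2$. After the switching, Eq.~(\ref{rem}) gives, in $L^1$,
\[
\delta^{-2}f=\nu(w^4)_y-\sum_j\partial_y\big(\partial_y^2-\dot y_j-6w\big)P_{\kappa_j}(y-y_j)+o(1).
\]
Outside the radiation region, these terms cancel up to $O(e^{-\gamma s})+o(1)$, by Eq.~(\ref{P}) and Sec.~V. Inside it, we use (\ref{wv}) and $\int|v^3v_1|\le\|v\|_2\|v_1\|_2\sup v^2$. Thus
\be
\delta^{-2}\|f(s)\|_1\lesssim\sup_{\xi\le p_Ns/2}|v(\xi,s)|^2+e^{-\gamma s}+o(1). \label{fs}
\ee
The square in (\ref{fs}) matches the one in (\ref{key}). This is why the obstacle had to be made quartic.

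Take any sequence $\delta\to0$. Along a subsequence, $\delta^2\tau_*$ converges to some $\sigma_*$, and the uniformly Lipschitz functions
\[
\sigma\mapsto\int_0^{\min(\sigma/\delta^2,\,\tau_*)}\|f\|_1\,ds
\]
converge uniformly to a function ${\cal F}(\sigma)$. For each $0<\sigma<\sigma_*$ we apply (\ref{key}) to $\tilde w$ at $s=\sigma/\delta^2$, at a point where the supremum in (\ref{fs}) is attained. Inserting the result in (\ref{fs}) and using Fatou's lemma, we arrive at
\be
{\cal F}(\sigma)\le C\int_0^\sigma{\cal F}(\sigma')\log\big(2+1/{\cal F}(\sigma')\big)\,d\sigma'.
\ee
The integral of $1/[{\cal F}\log(2+1/{\cal F})]$ diverges at zero. By Osgood's lemma, ${\cal F}\equiv0$. In other words,
\be
\int_0^{\tau_*}\|f\|_1\,ds\to0. \label{zero}
\ee

It follows that $H_m(v)\to H_m(q_0)$, uniformly on $[0,\tau_*]$. By (\ref{key}), $v$ tends to zero uniformly in the radiation region along any sequence of times in $[0,\tau_*]$ that tends to infinity. Together with (\ref{sol}), this shows that (\ref{H1}) and (\ref{H2}) hold strictly at $\tau_*$ when $\delta$ is small. By continuity, $\tau_*=\bar\tau\delta^{-2}$.

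\section{Return to the Laboratory Coordinates}

To locate the solitons at $\tau\sim\delta^{-2}$, we need $k_j^*$ with an error $o(\delta^2)$. Let $\lambda_j(s)$ be the $j$th eigenvalue of $w(\cdot,s)$, and $\phi_j$ its normalized eigenfunction. By (\ref{zero}), $\lambda_j$ stays near $-\kappa_j^2$ and is uniformly isolated. Equation (\ref{rem}) gives
\[
\dot\lambda_j=\delta^2\nu\int(w^4)_y\,\phi_j^2\,dy+O(\delta^3).
\]
Near $y_j$, the field $w$ and its derivative differ from those of $Q_{k_j^*}(y-y_j)$ by $O(\delta+e^{-\gamma s})$. Hence $\phi_j$ differs by the same amount, in $L^2$, from the even ground state of that soliton. By parity, the integral is $O(\delta+e^{-\gamma s})$.

We integrate up to $s_1=\delta^{-1/2}$ and use (\ref{finite}):
\be
\lambda_j(s_1)=\lambda_j(0)+\delta^2\nu\int_0^\infty\!\!\int(q^4)_\xi\,\phi_j^2\,d\xi\,d\tau+o(\delta^2). \label{shift}
\ee
Here $\phi_j$ now belongs to the KdV solution $q(\cdot,\tau)$, and the time integral converges exponentially.

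At time $s_1$ the remainder $r$ is smaller than any power of $\delta$ near the solitons. Equation (\ref{image}) and first-order perturbation theory then give
\[
\lambda_j(s_1)=-(k_j^*)^2+\tfrac12\delta^2\kappa_j\int P_{\kappa_j}(y)\sech^2(\kappa_jy)\,dy+o(\delta^2).
\]
Finally, $\Theta$ is bounded near $\tau=0$. So $w(\cdot,0)$ has a Taylor expansion in $\delta$ in the uniform norm, and so has $\lambda_j(0)$. Combining these facts, we obtain
\be
k_j^*=\hat\kappa_j+o(\epsilon^4),\qquad \hat\kappa_j=\kappa_j+\epsilon^2\kappa_j'+\epsilon^4\kappa_j'', \label{khat}
\ee
where $\kappa_j'$ and $\kappa_j''$ depend on $q_0$ alone. For example,
\[
\kappa_j'=-\frac1{6\kappa_j}\int\left(13q_0^2-7q_0''+4q_0'\Theta\right)\phi_j^2\,d\xi\,\Big|_{\tau=0}.
\]

Introduce the KdV phases and the multiple-time phases,
\be
\begin{aligned}
\theta_j^0&=\kappa_j\left[\xi-\xi_j-4\kappa_j^2\tau_3\right],\\
\theta_j&=\hat\kappa_j\left[\xi-\xi_j-4\hat\kappa_j^2\tau_3+16\hat\kappa_j^4\tau_5-64\hat\kappa_j^6\tau_7\right].
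\end{aligned}
\ee
We can now state the result.

\emph{Let $q_0$ be a real Schwartz function with $e^{a_0\xi}q_0\in L^2$ for some $a_0>0$. Let $u$ solve Eq.~(\ref{rlw}) with $u(x,0)=\epsilon^2q_0(\epsilon x)$. For every $\bar\tau>0$, the following hold as $\epsilon\to0$, uniformly for $0\le t\le\bar\tau\epsilon^{-7}$. First, uniformly in $x\in\mathbb R$,}
\be
u(x,t)=\epsilon^2\Big[q(\xi,\tau_3)-2\sum_{j=1}^N\kappa_j^2\left(\sech^2\theta_j-\sech^2\theta_j^0\right)\Big]+o(\epsilon^2). \label{res1}
\ee
\emph{Second, the reflection coefficients of the field (\ref{tr}), taken at $s=\tau_3$, satisfy}
\be
\int_0^\infty\left|R_\pm(k)-R_\pm^0(k)\,e^{\pm i[(2k)^3\tau_3+(2k)^5\tau_5+(2k)^7\tau_7]}\right|^2dk\to0. \label{res2}
\ee
\emph{Third, for every $m\ge0$, the $H^m$ norm of $v=\epsilon^{-2}u$ in the variable $\xi$ stays bounded, and}
\be
H_m(v)=H_m(q_0)+o(1). \label{res3}
\ee

Equation (\ref{res3}) was obtained in Sec.~VII. For (\ref{res1}), it suffices to test sequences of times. If $\tau$ stays bounded, the sum tends to zero and (\ref{finite}) applies. If $\tau\to\infty$, then $q$ cancels the terms containing $\theta_j^0$, by (\ref{kdvas}). The field vanishes in the limit in the radiation region, and elsewhere it is given by (\ref{sol}) and (\ref{khat}).

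For (\ref{res2}), we apply (\ref{L1}) and (\ref{L2}) with ${\cal F}=0$, and use $|\Delta_\pm|\le2$ near $k=0$. The segment joining $\tilde w$ to $w$ has length $O(\delta^2)$ in $L^1$, so it does not affect these estimates. The last term of $\varphi$ may be dropped because $\delta^3s\to0$. This completes the proof.

\section{Final Remarks}

The solitary wave of \cite{source} carries the phase $\theta_j$ and solves each equation of the hierarchy in its own slow time. We have shown that, through the time $\tau_7$, the same law governs every soliton that emerges from an arbitrary localized profile. Equation (\ref{res2}) is the corresponding law for the radiation. When $R_\pm^0\not\equiv0$, omitting either $\tau_5$ or $\tau_7$ from it causes an error of order one. Both higher flows are therefore visible in the dynamics of the RLW equation.

The obstacle has the same formal size as the flow in $\tau_7$, but its effect does not accumulate. Its only trace in Eqs.~(\ref{res1})--(\ref{res3}) is its contribution to $\kappa_j''$, through (\ref{image}) and the convergent integral (\ref{shift}). Such shifts were computed formally for two-soliton collisions in \cite{hk}. In particular, taking $R_\pm^0=0$, the leading multiple-time term is uniformly valid on this time scale for any number of solitons.

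The result has limitations. The compactness argument gives no rate of convergence. The phase of the radiation is followed in the scattering variables, not pointwise in $x$. Nor do we claim that the series can be summed for $N\ge2$, or that collisions are elastic; in the regimes of \cite{mmm} they are not. How far beyond $t\sim\epsilon^{-7}$ the KdV integrals remain almost constant is left open.

\begin{thebibliography}{99}
\bibitem{pere} D. H. Peregrine, J. Fluid Mech. {\bf 25}, 321 (1966).
\bibitem{bbm} T. B. Benjamin, J. L. Bona and J. J. Mahony, Philos. Trans. Roy. Soc. London A {\bf 272}, 47 (1972).
\bibitem{source} R. A. Kraenkel, M. A. Manna, V. Merle, J. C. Montero and J. G. Pereira, Phys. Rev. E {\bf 54}, 2976 (1996).
\bibitem{komi} Y. Kodama and A. V. Mikhailov, in {\it Algebraic Aspects of Integrable Systems} (Birkh\"auser, Boston, 1997).
\bibitem{bps} J. L. Bona, W. G. Pritchard and L. R. Scott, Lectures in Appl. Math. {\bf 20}, 235 (1983).
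\bibitem{hjy} Y. Hong, J. Jang and C. Yang, arXiv:2501.10899.
\bibitem{hj} Y. Hong and J. Jang, arXiv:2609.30786.
\bibitem{ko} Y. Kodama, Phys. Lett. A {\bf 107}, 245 (1985).
\bibitem{hk} Y. Hiraoka and Y. Kodama, {\it Normal Form and Solitons}, arXiv:nlin/0206021.
\bibitem{bam} D. Bambusi, arXiv:1910.04423.
\bibitem{gpr} M. Gallone, A. Ponno and B. Rink, arXiv:2010.03520.
\bibitem{gp} M. Gallone and A. Ponno, arXiv:2202.13454.
\bibitem{bcm} D. Bambusi, A. Carati and A. Maiocchi, arXiv:2606.07018.
\bibitem{weg} R. Wegner, arXiv:2606.10687.
\bibitem{mw} J. R. Miller and M. I. Weinstein, Comm. Pure Appl. Math. {\bf 49}, 399 (1996).
\bibitem{mmm} Y. Martel, F. Merle and T. Mizumachi, arXiv:0803.4020; Y. Martel and F. Merle, arXiv:0911.0932.
\bibitem{kn} D. J. Kaup and A. C. Newell, Proc. Roy. Soc. London A {\bf 361}, 413 (1978).
\bibitem{dz} P. Deift and X. Zhou, Acta Math. {\bf 188}, 163 (2002).
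\bibitem{gt} K. Grunert and G. Teschl, Math. Phys. Anal. Geom. {\bf 12}, 287 (2009). The result goes back to Shabat and to Tanaka.
\bibitem{ms} T. R. Marchant and N. F. Smyth, IMA J. Appl. Math. {\bf 56}, 157 (1996).
\bibitem{ckstt} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, J. Amer. Math. Soc. {\bf 16}, 705 (2003).
\bibitem{pw} R. L. Pego and M. I. Weinstein, Commun. Math. Phys. {\bf 164}, 305 (1994).
\bibitem{mt} T. Mizumachi and N. Tzvetkov, RIMS K\^oky\^uroku Bessatsu {\bf B49}, 33 (2014); arXiv:1403.5321.
\bibitem{dt} P. Deift and E. Trubowitz, Comm. Pure Appl. Math. {\bf 32}, 121 (1979).
\bibitem{zf} V. E. Zakharov and L. D. Faddeev, Funct. Anal. Appl. {\bf 5}, 280 (1971).
\bibitem{rem} C. Remling, Ann. of Math. {\bf 174}, 125 (2011).
\bibitem{gs} F. Gesztesy and B. Simon, Acta Math. {\bf 176}, 49 (1996).
\end{thebibliography}
\end{document}
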